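\documentclass{article}
\usepackage{amsmath,amssymb}\usepackage[margin=1in]{geometry}
\newcommand\N{{\mathbb N}} \newcommand\K{{\mathbf K}} \newcommand\M{{\mathbf M}}
\newcommand\qed{\hfill\rule{1ex}{1.5ex}}
\newtheorem{thr}{Theorem} \newtheorem{lem}{Lemma} \newtheorem{nt}{Note}
\newtheorem{prp}{Proposition} \newtheorem{dfn}{Definition}
\newtheorem{cor}{Corollary}
\begin{document}

\title{Indivisible Information of Maximal Density;\\
Randomness and Initial Segments of Turing Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random sequence never has minimal Turing degree. We show that any unbounded
recursive allowance for the Deficiency of Randomness removes this obstacle. For
every oracle and every recursive non-decreasing unbounded $g$, some sequence of
minimal degree has all its $n$-bit prefixes of complexity at least
$n-g(n)-O(1)$ relative to the oracle. Thus minimal degrees reach Hausdorff
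dimension 1, both effective and classical. They also contain diagonally
non-recursive functions of arbitrarily slow recursive growth. This answers
questions of Greenberg, Khan and Miller. Both facts follow from an exact
criterion for an avoidance problem to have a solution of minimal degree.
Moreover, every countable upper semilattice with a zero and a least non-zero
element is isomorphic to an initial segment of the degrees in which each
non-zero degree contains such an almost random sequence.
\end{abstract}

\vspace{1pc}\centerline{\bf\large I. INDIVISIBLE INFORMATION}

\addtocounter{section}{-1}\section{Initial Remarks}
\subsection{Introduction}

The information in a random sequence can be divided at will. Its even digits are
non-recursive and tell nothing about the odd ones, and each half can be halved
again. Sequences of {\em minimal} Turing degree stand at the other extreme. Such
a sequence is non-recursive, and any sequence computed from it is either
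recursive or computes it back. Section 5 of [Levin] uses them as the example of
exotic degrees, to be discarded as negligible. The Laws of Randomness and
Independence of that work each ask a quantity to be finite: the deficiency of
randomness in one case, the information about a given sequence $\beta$ in the
other. How much rests on this finiteness?

Consider a simple example. Take a random sequence and copy its odd digits, one
by one, into a very sparse set of even positions. The even half now computes the
whole, while the deficiency of the prefixes grows very slowly. So one way of
dividing the information can be blocked almost for free. Blocking all ways at
once is harder, since reductions may be partial and use their oracles
arbitrarily. The known constructions pay for it with infinitely many prefixes
of very low complexity.

We show that this price is unnecessary. For any $\beta$ and any recursive
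non-decreasing unbounded $g$, there is a binary sequence $\xi$ of minimal degree
whose prefixes $\xi_n$ all satisfy
$$\K(\xi_n/\beta)\ \ge\ n-g(n)-O(1).$$
E.g., $\beta$ may be the set of true arithmetical sentences and $g$ an inverse
of Ackermann's function. For bounded $g$ the inequality would make $\xi$ random,
and thus not minimal.

Part I solves a more general problem. A sequence is chosen term by term, with
$h(n)$ possible values at step $n$. At each step a censor, who need not be
recursive, forbids up to $k(n)$ of them. If $k(n)/h(n)\to0$, the censor can be
obeyed by a sequence with a strong form of minimality (Theorem~\ref{t1}).
Part II shows that this condition is exact (Theorem~\ref{t2}), derives the
inequality above (Theorem~\ref{t3}), and builds an arbitrary countable initial
segment on top of the sequence obtained (Theorem~\ref{t4}).

\subsection{Brief References}

Minimal degrees were found in [Spector]. By [Paris], a random oracle computes one
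with probability 0. In [Downey, Greenberg] a minimal degree of effective
{\em packing} dimension 1 was built; there only some of the prefixes are complex.
A diagonally non-recursive (DNR) function of minimal degree was obtained in
[Kumabe, Lewis] by Kumabe's method of bushy trees. The method gave, in
[Greenberg, Miller], a sequence of effective Hausdorff dimension 1 computing no
random sequence. It gave, in [Cai, Greenberg, McInerney], an initial chain of
degrees, each DNR relative to the previous one.

The closest works are [Khan, Miller] and [Liu]. The first makes a function of
minimal degree DNR relative to any given oracle. To separate the outputs of a
reduction above $N$ nodes, it divides the branching of the tree by about $2^N$.
The second lowers this factor to about $N$. Since $N$ is as large as the product
of all earlier branchings, both need a very fast growing bound $h$. The
questions whether $h$ may grow slowly, and what Hausdorff dimension (effective
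or classical) minimal degrees can have, are raised in [Greenberg, Miller] and
[Khan, Miller]. We know of no earlier proof that this dimension can be positive.

The new step here is a separation lemma whose loss is a {\em constant},
independent of $N$ (Lemmas~\ref{l2} and \ref{l3}). It rests on an inequality of
[Talagrand]. The calculus of bushes, and the plan of separating nodes one stage
late while dropping those which do not respond, come from [Kumabe, Lewis] and
[Khan, Miller]. Definition~\ref{d1} is a variant of the tree bases of [Lewis].
Section~\ref{4} follows the classical route of [Lachlan, Lebeuf] and [Lerman],
with lattice representations in the manner of [J\'onsson], [Pudl\'ak] and
[Kjos-Hanssen]. We give it in full, since a new step has to be inserted.

\subsection{Conventions}

Strings are finite and sequences infinite; their terms are numbered from 0. The
length of $\sigma$ is $|\sigma|$, and $\alpha_n$ is the prefix of $\alpha$ of
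length $n$. We write $\sigma\subset\tau$ if $\sigma$ is a prefix of $\tau$,
possibly equal to it. Strings are {\em incompatible} if neither is a prefix of
the other. Logarithms are binary. An {\em order} is a recursive non-decreasing
unbounded function $\N\to\N$.

By $\Theta$ we denote a recursive sequence of non-empty finite sets $\Theta_n$,
given by lists. A $\Theta$-string or $\Theta$-sequence has its $n$-th term in
$\Theta_n$. If $\Theta_n=\{0,\dots,h(n)-1\}$, we speak of $h$-strings and
$h$-sequences. A {\em reduction} $\Phi(\rho,\gamma)$ is a total recursive map
from pairs of strings to binary strings, monotone in both arguments with respect
to $\subset$. Its value on sequences is the union of its values on their
prefixes, and may be finite. Every Turing reduction with two oracles and binary
output has this form.

Let $h,k:\N\to\N$ be recursive and $1\le k<h$. An {\em $(h,k)$-censor} assigns
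to each $h$-string $\sigma$ a set of at most $k(|\sigma|)$ forbidden values. An
$h$-sequence $\alpha$ {\em obeys} it if $\alpha(n)$ is never forbidden for
$\alpha_n$; likewise for strings. Censors are arbitrary, unless said to be
recursively enumerable (r.e.).

A {\em semimeasure} is a function $\mu$ from binary strings to $[0,1]$ with
$\mu(x)\ge\mu(x0)+\mu(x1)$. The largest, within a constant factor, semimeasure
r.e. in $\beta$ is $\M(x/\beta)$. The prefix complexity satisfies
$\K(x/\beta)\ge-\log\M(x/\beta)-O(1)$. The {\em effective Hausdorff dimension}
of a binary sequence $\xi$ is $\liminf\K(\xi_n)/n$.

\section{\label{1}Finite Case}
\subsection{Covering by Four Sets}

The point of the following bound is that it does not depend on the size of $U$.

\begin{prp}\label{p1} Let a family $S$ contain at least a fraction $\delta>0$
of all subsets of a finite set $U$. Then some four members of $S$, not
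necessarily distinct, cover all but at most $4\log(1/\delta)$ elements of $U$.
\end{prp}

\paragraph{Proof:} Identify subsets of $U$ with points of $\{0,1\}^U$, and let
$P$ be the uniform distribution. For non-empty families $S_1,S_2$, let $f(x)$ be
the minimum, over $y\in S_1$ and $z\in S_2$, of the number of coordinates where
$x$ differs from both $y$ and $z$. We use Talagrand's inequality: the mean of
$2^f$ is at most $1/(P(S_1)P(S_2))$.

Here is its proof, by induction on $|U|$; the case of empty $U$ is trivial.
Remove one coordinate. Let $B_i$ be the projection of $S_i$, and $S_i^v$ its
section at the value $v$ of the removed coordinate. Put
$$u(v)=\max\{1/2,\ P(S_1^v)/P(B_1),\ P(S_2^v)/P(B_2)\}\ \in[1/2,1].$$
Given $v$, the mean of $2^f$ is at most $1/(u(v)P(B_1)P(B_2))$. To see this,
apply the induction hypothesis to $(S_1^v,B_2)$, or to $(B_1,S_2^v)$, or, at the
cost of one more coordinate, to $(B_1,B_2)$. Let $t$ be the mean of $u$. Then
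$P(S_i)\le tP(B_i)$. Since $1/u\le3-2u$ on $[1/2,1]$, the mean of $1/u$ is at
most $3-2t\le t^{-2}$. This completes the induction.

Now let $S_1=S_2=S$, and let $\bar x$ be the complement of $x$. Some $x$ has
$2^{f(x)}+2^{f(\bar x)}\le2\delta^{-2}$, whence
$f(x)+f(\bar x)\le4\log(1/\delta)$. Two members of $S$ cover all but $f(x)$
elements of $x$, and two more cover all but $f(\bar x)$ elements of $\bar x$.
\qed

\subsection{Bushes}

A {\em tree} with root $\tau$ is a set of $h$-strings extending $\tau$, which
contains $\tau$ and is closed under taking prefixes of length $\ge|\tau|$. The
{\em children} of a node are its extensions by one term. Let $c$ be a
non-negative function of lengths. A {\em $c$-bush} is a finite tree in which
each non-leaf $\rho$ has more than $c(|\rho|)$ children. A single node is a
$c$-bush. A set $A$ is {\em $c$-big over $\tau$} if it contains all leaves of
some $c$-bush with root $\tau$. For r.e. $A$ and recursive rational $c$, this
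is an r.e. property.

\begin{nt}\label{n1} (1) If $A$ is $c$-big over each leaf of a $c$-bush with
root $\tau$, then $A$ is $c$-big over $\tau$.

(2) If $A_1\cup\dots\cup A_r$ is $rc$-big over $\tau$, then some $A_i$ is
$c$-big over $\tau$.\end{nt}

For (1), attach bushes to the leaves. For (2), mark each leaf of the bush by the
index of a set containing it. Then, moving to the root, mark each node by an
index shared by more than $c$ of its children. The mark of the root is the $i$
required.

\section{\label{2}Infinite Case}
\subsection{Self-Recording Sequences}

A {\em pattern} is a $\Theta$-string or $\Theta$-sequence with some terms
replaced by stars. Its {\em instances} are the $\Theta$-strings or
$\Theta$-sequences obtained by filling in the stars.

\begin{dfn}\label{d1} A non-recursive sequence $\alpha$ is {\em self-recording}
if, for every $\Theta$ and every reduction $\Phi$, one of the following holds.
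\begin{enumerate}
\item[(i)] There is a $\Theta$-string $\gamma$ such that $\Phi(\alpha,G)$ is
finite or recursive for all $\Theta$-sequences $G\supset\gamma$.
\item[(ii)] There is a pattern, recursive in $\alpha$ and with infinitely many
stars, such that for each of its instances $G$ the output $\Phi(\alpha,G)$ is
finite or computes $\alpha$.
\end{enumerate}\end{dfn}

If each $\Theta_n$ is $\{0\}$, there is only one $G$, and the condition says
that $\alpha$ has minimal degree. Other $\Theta$ are needed only in
section~\ref{4}, and may be ignored on a first reading.

\begin{thr}\label{t1} If $k(n)/h(n)\to0$, then every $(h,k)$-censor is obeyed
by a self-recording sequence.\end{thr}

The proof takes the rest of this section.

\subsection{Conditions}

A {\em condition} $(\sigma,T,W,a,b)$ consists of an r.e. tree $T$, an arbitrary
tree $W\subset T$ with root $\sigma$, and recursive rational functions $a\ge1$,
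$b\ge0$ with $b/a\to\infty$. Each $\tau\in W$ must have more than $b(|\tau|)$
children in $W$ and at most $a(|\tau|)$ children in $T\setminus W$. Here and
below, inequalities between functions are required only for arguments
$\ge|\sigma|$. Algorithms will see only $T$, while the sequence must stay in $W$.

The {\em paths} of a condition are the infinite paths of $W$. Another condition
is {\em stronger} if its tree $W'$ is contained in $W$. We may always move the
root to any $\tau\in W$, keeping only the extensions of $\tau$.

\begin{nt}\label{n2} Let $\tau\in W$, and let $c\ge0$ be recursive and rational.

(1) If $S\subset T$ is a $(c+a)$-bush with root $\tau$, then $S\cap W$ is a
$c$-bush whose leaves are leaves of $S$.

(2) Let $c\le b$ and $(b-c)/(a+c)\to\infty$. If $A$ is not $c$-big over $\tau$,
there is a stronger condition $(\tau,T,W',a+c,b-c)$ with $W'\cap A=\emptyset$.
\end{nt}

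In (1), each node loses at most $a$ children. In (2), let $W'$ consist of the
extensions $\rho\in W$ of $\tau$ such that $A$ is not $c$-big over any $\rho'$
with $\tau\subset\rho'\subset\rho$. By Note~\ref{n1}(1), $A$ is $c$-big over at
most $c$ children of such a $\rho$.

\begin{prp}\label{p2} For any condition, any $\Theta$ and any reduction $\Phi$,
there is a stronger condition all of whose paths $\alpha$ satisfy (i) or (ii) of
Definition~\ref{d1}.\end{prp}

This implies Theorem~\ref{t1}. Start with the empty root, the tree $T$ of all
$h$-strings, the tree $W$ of those obeying the censor, $a=k$ and $b=h-k-1$.
Apply the Proposition in turn to the countably many pairs $\Theta,\Phi$. After
the $i$-th application, move the root to a longer string that disagrees with
the $i$-th recursive sequence. This is possible since $b\to\infty$. The union
of the roots is a path of all the conditions, and is as required.

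\subsection{Separation at a Constant Cost}

To prove Proposition~\ref{p2}, fix a condition, $\Theta$ and $\Phi$. Let
$m=\lceil\sqrt{ab}\,\rceil$, so that $m/a\to\infty$ and $b/m\to\infty$. Move the
root far enough to have $4a\le m$ and $30m\le b$. {\em We assume that no
stronger condition has (i) true for all its paths}, since otherwise there is
nothing to prove.

For a $\Theta$-string $\gamma$ and a set $Y$ of binary strings, put
$$A_\gamma(Y)=\{\rho\in T:\ \Phi(\rho,\gamma')\mbox{ has a prefix in $Y$
for some $\Theta$-string }\gamma'\supset\gamma\}.$$
Then $A_\gamma(Y\cup Y')=A_\gamma(Y)\cup A_\gamma(Y')$. For finite $Y$ these
sets are uniformly r.e.

\begin{lem}\label{l1} For every $\tau\in W$ and every $\gamma$:
\begin{enumerate}
\item $A_\gamma(\{0,1\}^l)$ is $30m$-big over $\tau$, for each $l$.
\item If $J$ is a finite set of binary sequences and $Y_J$ consists of the
strings which are not prefixes of members of $J$, then $A_\gamma(Y_J)$ is
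$10m$-big over $\tau$.
\end{enumerate}\end{lem}

\paragraph{Proof:} If item 1 fails, Note~\ref{n2}(2) gives a stronger condition
on whose paths $\Phi(\alpha,G)$ is shorter than $l$ for all $G\supset\gamma$.
This contradicts our assumption.

If item 2 fails, the same Note gives a condition $(\tau,T,W',a',b')$ with
$a'\le11m$, such that each $\Phi(\rho,\gamma')$ with $\rho\in W'$ and
$\gamma'\supset\gamma$ is a prefix of a member of $J$. By item 1, and
Note~\ref{n2}(1) for the new condition, these outputs can be arbitrarily long.
Choose $\tau'\in W'$ and $\gamma'\supset\gamma$ such that $\Phi(\tau',\gamma')$
is a prefix of exactly one $y\in J$. Then all outputs on extensions of $\tau'$
in $W'$ and extensions of $\gamma'$ are prefixes of $y$.

This $y$ is recursive. To find $y_l$, search for $w\in\{0,1\}^l$ such that
$A_{\gamma'}(\{w\})$ is $11m$-big over $\tau'$. The string $y_l$ qualifies,
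since the $30m$-bush of item 1 leaves a $19m$-bush in $W'$. No other $w$ does,
since any $11m$-bush in $T$ with root $\tau'$ has a leaf in $W'$. So, moving the
root of $W'$ to $\tau'$, we get (i) with $\gamma'$ for all paths. This is again
a contradiction. \qed

\medskip The next lemma is the central one. Its error $\delta$ can be made
arbitrarily small, while the branching $2m$ stays fixed. So one set $Y$ can
serve any number of nodes at once.

\begin{lem}\label{l2} Let $\tau\in W$, $\gamma$ and $\delta>0$ be given. For all
sufficiently large $l$, a uniformly random set $Y\subset\{0,1\}^l$ makes
$A_\gamma(Y)$ $2m$-big over $\tau$ with probability $>1-\delta$.\end{lem}

\paragraph{Proof:} Suppose that for infinitely many $l$ at least a fraction
$\delta$ of the sets $Y$ fail. By Proposition~\ref{p1}, four failing sets cover
$\{0,1\}^l\setminus J_l$, where $|J_l|\le4\log(1/\delta)$. By Note~\ref{n1}(2),
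\begin{equation}\label{e1}
A_\gamma(\{0,1\}^l\setminus J_l)\mbox{ is not $8m$-big over }\tau.
\end{equation}
The sizes of $J_l$ are bounded. So, by compactness, along a subsequence of these
$l$ the sets $J_l$ converge to a finite set $J$ of binary sequences. That is,
for each $r$ and all large $l$ in the subsequence, every member of $J_l$ shares
its first $r$ digits with a member of $J$.

By Lemma~\ref{l1}(2) and Note~\ref{n2}(1), there is a $9m$-bush in $W$ with root
$\tau$ and leaves in $A_\gamma(Y_J)$. For each leaf $\rho$ choose
$\gamma_\rho\supset\gamma$ with $\Phi(\rho,\gamma_\rho)\in Y_J$. Take $l$ in the
subsequence so large that these finitely many outputs are shorter than $l$ and
none is a prefix of a member of $J_l$. Then every extension of $\rho$ in
$A_{\gamma_\rho}(\{0,1\}^l)$ belongs to $A_\gamma(\{0,1\}^l\setminus J_l)$. By
Lemma~\ref{l1}(1), the latter set is $30m$-big over each leaf $\rho$. So it is
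$9m$-big over $\tau$, contrary to (\ref{e1}). \qed

\medskip Let $\pi$ be a finite pattern. A {\em labelled bush over $(\tau,\pi)$}
is an $m$-bush with root $\tau$ and more than one node, in which each leaf
$\rho$ carries a pattern $\pi_\rho\supset\pi$ with no new stars. Its
{\em outputs} are the strings $\Phi(\rho,\gamma)$, where $\rho$ is a leaf and
$\gamma$ is an instance of $\pi_\rho$. Several labelled bushes are
{\em separated} if any two outputs of different bushes are incompatible.

\begin{lem}\label{l3} For any $\tau_1,\dots,\tau_N\in W$ and any finite patterns
$\pi_1,\dots,\pi_N$, there are separated labelled bushes $S_i\subset W$ over
$(\tau_i,\pi_i)$.\end{lem}

\paragraph{Proof:} At first let $S_i$ consist of $\tau_i$ and its children in
$W$, all labelled $\pi_i$. We make one round for each choice of indices $i<j$, a
filling $s$ of the stars of $\pi_i$, and a filling $s'$ of the stars of $\pi_j$.
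Write $\pi[s]$ for the instance of $\pi$ given by $s$.

In such a round, take $\delta$ less than the reciprocal of the total number of
leaves of the current $S_i$ and $S_j$. By Lemma~\ref{l2}, there are $l$ and
$Y\subset\{0,1\}^l$ such that
\begin{itemize}
\item $A_{\pi_\rho[s]}(Y)$ is $2m$-big over $\rho$, for each leaf $\rho$ of $S_i$;
\item $A_{\pi_\rho[s']}(\{0,1\}^l\setminus Y)$ is $2m$-big over $\rho$, for each
leaf $\rho$ of $S_j$.
\end{itemize}
By Note~\ref{n2}(1), we can attach to each such $\rho$ an $m$-bush in $W$ with
leaves in the corresponding set. The membership of a new leaf in this set is
witnessed by an extension of $\pi_\rho[s]$ or $\pi_\rho[s']$. Label the leaf by
$\pi_\rho$ followed by the additional terms of that extension.

Now the outputs of $S_i$ with filling $s$ have prefixes in $Y$, and those of
$S_j$ with filling $s'$ have prefixes in $\{0,1\}^l\setminus Y$. So they are
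incompatible. Later rounds only extend outputs, and preserve this. No round
removes any node. \qed

\subsection{Recovering the Sequence}

We finish the proof of Proposition~\ref{p2} by enumerating a tree $T'\subset T$.
To {\em process} a labelled bush $S\subset T$ means to search for
\begin{itemize}
\item an $(m/2)$-bush $S'\subset S$ with the same root, whose leaves are leaves
of $S$, and
\item separated labelled bushes $S_\tau\subset T$ over $(\tau,\pi_\tau*)$, one
for each leaf $\tau$ of $S'$.
\end{itemize}
Here $\pi_\tau*$ is the label of $\tau$ with a star appended. When the search
succeeds, we put $S'$ into $T'$ and start processing each $S_\tau$. We begin
with the bush formed by $\sigma$ and its children in $W$, with empty labels.
This is a finite amount of data, so $T'$ is r.e.

If the root of $S$ is in $W$, the search succeeds. Indeed, $S\cap W$ is a
possible $S'$ by Note~\ref{n2}(1), and Lemma~\ref{l3} supplies the bushes
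$S_\tau$. The $S'$ actually found may contain nodes outside $W$, but this does
no harm. Each node of $W'=W\cap T'$ is a non-leaf of one of the bushes $S'$. So
it has more than $m/2$ children in $T'$, at most $a$ of them outside $W$. Thus
$(\sigma,T',W',a,m/2-a)$ is a stronger condition.

Let $\alpha$ be any of its paths. It passes through the roots
$\sigma=\sigma^0\subset\sigma^1\subset\cdots$ of successively processed bushes
$S^0,S^1,\dots$, where $\sigma^{i+1}$ is a leaf of $S^i$. The label of each of
these leaves extends the previous label and has one more star. Their union is a
pattern recursive in $\alpha$, with infinitely many stars. Let $G$ be an
instance of it, and let $y=\Phi(\alpha,G)$ be infinite.

Given $y$ and $S^i$, we find $S^{i+1}$ as follows. Process $S^i$, obtaining the
bushes $S_\tau$. One of them is $S^{i+1}$, and its leaf $\sigma^{i+2}$ has an
output which is a prefix of $y$. By separation, no other $S_\tau$ has such an
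output. So $y$ computes all $\sigma^i$, and hence $\alpha$. This gives (ii) and
proves Proposition~\ref{p2} and Theorem~\ref{t1}. \qed

\vspace{2pc}\centerline{\bf\large II. APPLICATIONS}

\section{\label{3}Randomness and Dimension}
\subsection{The Exact Condition for Avoidance}

Let $\varphi_n^\beta$ be the $n$-th function partial recursive in $\beta$. A
function $f$ is {\em DNR relative to $\beta$} if $f(n)\ne\varphi_n^\beta(n)$
whenever the latter is defined.

\begin{thr}\label{t2} For recursive $h,k$ with $1\le k<h$, the following are
equivalent:
\begin{enumerate}
\item $k(n)/h(n)\to0$.
\item Every $(h,k)$-censor is obeyed by a sequence of minimal degree.
\item Every r.e. $(h,k)$-censor is obeyed by a sequence of minimal degree.
\end{enumerate}\end{thr}

\paragraph{Proof:} Theorem~\ref{t1} gives (1)$\Rightarrow$(2), and
(2)$\Rightarrow$(3) is trivial. If (1) fails, there are an integer $c\ge2$ and a
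recursive sequence $n_0<n_1<\cdots$ with $h(n_i)\le ck(n_i)$. At step $n_i$
forbid the values congruent to $\varphi_i(i)$ modulo $c$, if $\varphi_i(i)$ is
defined. For any obeying $\alpha$, the function $i\mapsto\alpha(n_i)\bmod c$ is
DNR and bounded by a constant. Every such function computes a completion of
Peano Arithmetic [Jockusch], and therefore a Martin-L\"of random sequence. The
even and odd halves of the latter have incomparable degrees. So $\alpha$ is not
minimal. \qed

\begin{cor} For every $\beta$ and every order $h\ge2$, some function $f<h$ of
minimal degree is DNR relative to $\beta$.\end{cor}

This is the case $k=1$.

\subsection{Almost Random Sequences}

\begin{thr}\label{t3} For every semimeasure $\mu$ and every order $g$ there is a
self-recording $\alpha$ with the following property. Each degree above or equal
to that of $\alpha$ contains a binary sequence $\xi$ such that
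\begin{equation}\label{e2}
\mu(\xi_n)\ \le\ 2^{\,g(n)-n+3}\quad\mbox{for all }n.
\end{equation}
In particular, some $\xi$ of minimal degree satisfies (\ref{e2}).\end{thr}

\paragraph{Proof:} Let $D(x)=2^{|x|}\mu(x)$. One more digit at most doubles $D$.
Also, a uniformly random continuation of $x$ ever brings $D$ above $cD(x)$ with
probability at most $1/c$ (Ville's inequality). Indeed, the minimal extensions
$z$ of $x$ with $D(z)>cD(x)$ are pairwise incompatible, so $\sum\mu(z)\le\mu(x)$.

Choose recursively $0=n_0<n_1<\cdots$ so that $l_i=n_{i+1}-n_i-1>i$, and
$g(n_i)\ge(i+1)(i+3)$ for $i\ge1$. Let $h(i)=2^{l_i}$ and $k(i)=h(i)/2^{i+1}$.
From position $n_i$ on, $\xi$ will consist of the $l_i$ binary digits of
$\alpha(i)$, followed by one free digit.

Given $\alpha_i$, there are $2^i$ possible prefixes $x$ of $\xi$ of length
$n_i$, one for each choice of the earlier free digits. Forbid a value of
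$\alpha(i)$ if, for one of these $x$, appending its digits brings $D$ above
$4^{i+1}D(x)$ at some point. At most a fraction $2^i/4^{i+1}\le k(i)/h(i)$ of
the values is forbidden. Let $\alpha$ be a self-recording sequence obeying this
censor. Then, whatever the free digits are, for $n_i\le n<n_{i+1}$ we have
$$\log D(\xi_n)\ \le\ \sum_{j\le i}(2j+3)\ =\ (i+1)(i+3)\ \le\ g(n)+3.$$
If the free digits spell a sequence $\eta$ which computes $\alpha$, then $\xi$
has the degree of $\eta$. \qed

\medskip With $\mu=\M(\cdot/\beta)$ this gives the inequality of the
Introduction. Since $\M(x)$ is at least a constant times $2^{-|x|}$, it also
gives $\log(\M(\xi_n/\beta)/\M(\xi_n))\le g(n)+O(1)$. So the deficiency of
randomness of the prefixes, and the help that $\beta$ gives in predicting them,
are both at most $g(n)+O(1)$.

\begin{cor}\label{c2} Some sequence of minimal degree has effective Hausdorff
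dimension 1. The set of all binary sequences of minimal degree has Hausdorff
dimension 1. Moreover, for any order $g$ and any strings $x_j$ whose extensions
cover this set, $\sum_j2^{\,g(|x_j|)-|x_j|}>1/16$.\end{cor}

\paragraph{Proof:} Suppose the sum is at most $1/16$. Let $\mu(x)$ be 16 times
the part of the sum taken over $x_j\supset x$. This is a semimeasure, and no
$\xi$ satisfying (\ref{e2}) extends any $x_j$. This contradicts
Theorem~\ref{t3}. The claims on dimension follow with
$g(n)=\lfloor\sqrt n\rfloor$. \qed

\medskip The function $g$ must be unbounded, since the minimal degrees form a
null set. Nor can it be an arbitrary non-decreasing unbounded function. Any null
set is covered infinitely often by strings $x_j$ with $\sum2^{-|x_j|}<\infty$.
For a slow enough $g$ the series $\sum2^{\,g(|x_j|)-|x_j|}$ still converges, and
its tails give covers of arbitrarily small weight.

\section{\label{4}Initial Segments of Turing Degrees}
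\subsection{Tables}

Let $L$ be a finite lattice with $0\ne1$. A {\em space} over $L$ is a finite set
with equivalence relations $\equiv_x$, $x\in L$, such that $\equiv_0$ relates
all points, $\equiv_1$ is equality, and $\equiv_{x\vee y}$ is the intersection
of $\equiv_x$ and $\equiv_y$. Let $e(p,q)$ be the largest $x$ with $p\equiv_xq$.
This function is symmetric, equals 1 exactly when $p=q$, and satisfies
$e(p,r)\ge e(p,q)\wedge e(q,r)$. Conversely, any such function defines a space.
A {\em homomorphism} is a map which does not decrease $e$; an {\em embedding}
preserves $e$. Constant maps are homomorphisms.

\begin{lem}\label{l4} There is a recursive sequence of non-empty spaces
$\Theta_0\subset\Theta_1\subset\cdots$, called a {\em table} for $L$, such that:
\begin{enumerate}
\item Every space embeds into some $\Theta_n$.
\item Let $p\ne q$, $p'\ne q'$, $r\ne s$ be in $\Theta_n$, and
$e(r,s)\ge e(p,q)\wedge e(p',q')$. Then $r$ is joined to $s$ by a chain, each
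link of which is the image of $(p,q)$ or $(p',q')$ under an embedding
$\Theta_n\to\Theta_{n+1}$.
\end{enumerate}\end{lem}

\paragraph{Proof:} For item 1, add the $n$-th space to $\Theta_{n+1}$, with
$e=0$ between its points and all others. For item 2 we treat the finitely many
cases in turn, each time extending the space $\Xi\supset\Theta_n$ built so far.

Take six copies of $\Theta_n$. Mark the pair $(p,q)$ in the odd copies and
$(p',q')$ in the even ones. Glue the marked pairs into a chain from $r$ to $s$.
With $\Xi$ this makes a ring of seven {\em blocks}, in which neighbors share one
point, a {\em joint}. Let $u=e(p,q)\wedge e(p',q')$. The two joints of each
block have $e\ge u$.

A {\em walk} is a sequence of steps, each within one block. Its {\em value} is
the meet of $e$ over its steps. We claim that among the walks between two given
distinct points there is one of greatest value, and that it can be taken to be
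the single step if the points share a block. This greatest value is then the
required extension of $e$.

Deleting loops and merging consecutive steps within a block never lowers the
value. So only single steps, and walks going around the ring in one direction
without repeating a point, need be considered. Call such a walk {\em long} if it
crosses three consecutive blocks from joint to joint. At most one of these walks
between the given points is not long. Indeed, if the points share a block, any
of them but the single step crosses the six other blocks. If not, there are two
walks, and together they cross at least five blocks.

Any three consecutive blocks include an odd and an even copy. So the value $v$
of a long walk is at most $u$. Each end of the walk is then $\equiv_v$ to one,
and hence to both, joints of any block containing it. Therefore every other walk
considered has value $\ge v$. This proves the claim. \qed

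\subsection{Segments over a Self-Recording Sequence}

\begin{thr}\label{t4} Let $\alpha$ be self-recording, and let $L$ be a countable
upper semilattice with a least element. Then there is an initial segment of
Turing degrees whose non-zero members form a copy of $L$, the least of them being
the degree of $\alpha$.\end{thr}

The theorem of Lachlan and Lebeuf, relativized to $\alpha$, gives a copy of $L$
above $\alpha$. It does not exclude degrees which lie below members of this copy
and are incomparable with $\alpha$. Definition~\ref{d1} serves to exclude them.

\paragraph{Proof:} Adding a new greatest element, we may assume that $L$ has
$0\ne1$. Write $L$ as the union of finite subsemilattices
$L_0\subset L_1\subset\cdots$ containing 0 and 1. Each $L_i$ is a lattice; fix a
table for it. A space over $L_j$ is also a space over $L_i$ for $i\le j$. Two
strings are called {\em $x$-equivalent} if they have the same length and their
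corresponding terms are $\equiv_x$. By $G/x$ we denote the sequence of
$\equiv_x$-classes of the terms of $G$.

Let $\Theta,\Theta'$ be the tables for $L_i,L_j$, where $i\le j$. A
{\em substitution} is a map from $\Theta'$-sequences to $\Theta$-sequences of the
form
$$G'\ \mapsto\ G=\gamma\,w_0(G'(0))\,w_1(G'(1))\cdots,$$
with the list $\gamma,w_0,w_1,\dots$ recursive in $\alpha$. Here $\gamma$ is a
string, and $w_n$ is a {\em word}: a finite sequence of homomorphisms over $L_i$,
each from $\Theta'_n$ into the space $\Theta_d$ of its position $d$ in $G$. Each
$w_n$ must contain an embedding over $L_i$. Substitutions act on strings too,
and are closed under composition. For $x\in L_i$, the sequences $G/x$ and $G'/x$
are computable from each other and $\alpha$, by procedures independent of $G'$.

Three kinds of substitutions are available at once. We can {\em fix} a string
$\gamma$, taking $G=\gamma G'$. We can put the terms of $G'$ into the stars of a
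pattern as in Definition~\ref{d1}(ii). And we can pass from $L_i$ to $L_{i+1}$,
embedding each $\Theta'_n$ at a far enough position by Lemma~\ref{l4}(1) and
filling the other positions with constants.

We choose substitutions $P_0,P_1,\dots$, so that each $L_i$ is reached and
infinitely many of them fix a non-empty string. They determine unique sequences
$G^t$ with $G^t=P_t(G^{t+1})$. For $x\in L$ let ${\bf d}(x)$ be the degree of
$(\alpha,G^t/x)$, which is the same for all stages $t$ whose lattice contains
$x$. This map preserves joins, ${\bf d}(0)$ is the degree of $\alpha$, and
${\bf d}(1)$ is the degree of $(\alpha,G^0)$. It suffices to meet the following
countably many requirements:
\begin{enumerate}
\item[(A)] For $x\not\le y$, a given procedure does not reduce ${\bf d}(x)$ to
${\bf d}(y)$.
\item[(B)] For a given $\Phi$, the output $\Phi(\alpha,G^0)$ is finite, or is
recursive, or computes $\alpha$.
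\item[(C)] For a given $\Phi$, this output is finite, or its join with $\alpha$
has one of the degrees ${\bf d}(x)$.
\end{enumerate}
Each is met by substitutions which keep the current lattice and table $\Theta$.
It is met for all values of the remaining sequence, so later steps cannot undo it.

\medskip{\em Requirement (A).} The procedure concerns the sequences of the first
stage whose lattice contains $x,y$. Translated to the current stage, it tries to
compute $G/x$ from $\alpha$ and $G/y$. By Lemma~\ref{l4}(1), some $\Theta_n$ has
points with $e(p,q)=y$, so $p\equiv_yq$ and $p\not\equiv_xq$. Consider the
strings with $n$-th term $p$. If none of them makes the procedure produce the
$n$-th term of its output, fix any one of them. Otherwise take a string which
does. Its copy with $q$ in position $n$ gives the same answer. For one of the
two strings this answer is wrong; fix that one.

\medskip{\em Requirement (B).} The substitutions made so far are recursive in
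$\alpha$. So $\Phi(\alpha,G^0)$ equals $\Phi'(\alpha,G)$ for a reduction $\Phi'$
and the current sequence $G$. Apply Definition~\ref{d1} to $\Phi'$. In case (i)
fix $\gamma$; in case (ii) substitute into the pattern.

\medskip{\em Requirement (C).} Let $F(\gamma)$ be the output determined by a
current string $\gamma$. The map $F$ is monotone and recursive in $\alpha$. If
some substitution makes $F(G)$ finite for all $G$, apply it. Otherwise, after
any substitution, each string has extensions with arbitrarily long outputs.
Treating them in turn, we can then give any finitely many strings of equal
length a common suffix making all their outputs as long as we wish.

Call $x$ {\em sufficient} if $x$-equivalent strings always have compatible
outputs. The element 1 is sufficient, and substitutions preserve sufficiency.
Apply a substitution making the number of sufficient elements largest. We claim:

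\begin{quote}$(*)$ Let $p\ne q$ and $p'\ne q'$ be in $\Theta_n$, and let
$z=e(p,q)\wedge e(p',q')$ be insufficient. Then for every $\gamma$ with
$|\gamma|>n$ there is a word $w$ on $\Theta_n$ such that either
$\gamma w(p),\gamma w(q)$ or $\gamma w(p'),\gamma w(q')$ have incompatible
outputs.\end{quote}

Indeed, by maximality $z$ remains insufficient after $\gamma$ is fixed. So two
$z$-equivalent extensions of $\gamma$ have incompatible outputs, and their terms
in each position $d\ge|\gamma|$ lie in $\Theta_{d-1}\supset\Theta_n$. Change one
string into the other, one position at a time, using the chains of
Lemma~\ref{l4}(2). Append a common suffix, making the outputs of all the
intermediate strings pass the digit where the first and last outputs differ.
Then two neighboring strings have incompatible outputs. They differ in a single
position, by a link $(f(p),f(q))$ or $(f(p'),f(q'))$. Let $w$ have $f$ in this
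position and constants elsewhere. This proves $(*)$.

Every element other than 1 has the form $e(p,q)$, and the strings
$\gamma w(p),\gamma w(q)$ are $e(p,q)$-equivalent. So $(*)$ shows that the meet
of two sufficient elements is sufficient. Let $x$ be the least sufficient element.

Let $p\not\equiv_xq$ be in $\Theta_n$, and let $\gamma,\gamma'$ have the same
length $>n$. Then for some word $w$ the strings $\gamma w(p)$ and $\gamma'w(q)$
have incompatible outputs. To see this, note that $e(p,q)$ is insufficient, and
take $w$ from $(*)$ with $(p',q')=(p,q)$. Extend $w$ by constants until
$F(\gamma'w(q))$ passes a digit where $F(\gamma w(p))$ and $F(\gamma w(q))$
differ. If it is incompatible with the first of them, we are done. If with the
second, replace $w$ by the constant word $w(q)$.

Now build one more substitution $P$, with an initial string of length 1. Begin
$w_n$ with the inclusion map of $\Theta_n$. For each $\Theta$-string $\eta$ of
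length $n$ and each pair $p\not\equiv_xq$ in $\Theta_n$, extend $w_n$ so that
$P(\eta p)$ and $P(\eta q)$ have incompatible outputs. By the previous paragraph
this is possible, and the search is recursive in $\alpha$.

Let $\zeta=F(P(G))$ be infinite. Since $x$ is sufficient, $F(P(\eta))$ is a
prefix of $\zeta$ whenever $\eta$ is $x$-equivalent to a prefix of $G$. So
$\alpha$ and $G/x$ compute $\zeta$. Conversely, let $\eta$ be $x$-equivalent to
$G_n$. Then $F(P(\eta p))\subset\zeta$ if $p\equiv_xG(n)$, and by the choice of
$w_n$ this fails for all other $p$. So $\alpha$ and $\zeta$ compute $G/x$, term
by term. This meets (C). \qed

\begin{cor} Let $L$ be a countable upper semilattice with a zero and a least
non-zero element. For every $\beta$ and every order $g$, $L$ is isomorphic to an
initial segment of Turing degrees in which each non-zero degree contains a
binary sequence $\xi$ with $\K(\xi_n/\beta)\ge n-g(n)-O(1)$.

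If $L$ also has a greatest element, then the binary sequences $\xi$ such that
the degrees reducible to $\xi$ form a copy of $L$ make up a set of Hausdorff
dimension 1.\end{cor}

\paragraph{Proof:} Apply Theorem~\ref{t4} to $L\setminus\{0\}$ and the sequence
$\alpha$ of Theorem~\ref{t3}. For the first claim take $\mu=\M(\cdot/\beta)$.
For the second, repeat the proof of Corollary~\ref{c2}. \qed

\medskip Each of these sets is negligible in the sense of [Levin], since its
members compute minimal degrees. Yet it contains sequences which depart from
randomness, relative to any given oracle, more slowly than any given order. The
proof needs the least non-zero element, which carries all the dense information.
Whether every countable initial segment with a greatest non-zero element occurs
in dimension 1, e.g. a lattice with three atoms any two of which join to the
top, is not settled here.

\begin{thebibliography}{99}

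\bibitem{1} M. Cai, N. Greenberg and M. McInerney. DNR and Incomparable Turing
Degrees. {\em Forum Math. Sigma,} 4, 2016.

\bibitem{2} R. Downey and N. Greenberg. Turing Degrees of Reals of Positive
Effective Packing Dimension. {\em Inform. Process. Lett.,} 108:298-303, 2008.

\bibitem{3} N. Greenberg and J.S. Miller. Diagonally Non-Recursive Functions and
Effective Hausdorff Dimension. {\em Bull. London Math. Soc.,} 43:636-654, 2011.

\bibitem{4} C.G. Jockusch. Degrees of Functions with No Fixed Points. In
{\em Logic, Methodology and Philosophy of Science VIII,} 191-201, 1989,
North-Holland.

\bibitem{5} B. J\'onsson. On the Representation of Lattices.
{\em Math. Scand.,} 1:193-206, 1953.

\bibitem{6} M. Khan and J.S. Miller. Forcing with Bushy Trees.
{\em Bull. Symbolic Logic,} 23:160-180, 2017.

\bibitem{7} B. Kjos-Hanssen. Local Initial Segments of the Turing Degrees.
{\em Bull. Symbolic Logic,} 9:26-36, 2003.

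\bibitem{8} M. Kumabe and A.E.M. Lewis. A Fixed-Point-Free Minimal Degree.
{\em J. London Math. Soc.,} 80:785-797, 2009.

\bibitem{9} A.H. Lachlan and R. Lebeuf. Countable Initial Segments of the
Degrees of Unsolvability. {\em J. Symbolic Logic,} 41:289-300, 1976.

\bibitem{10} M. Lerman. {\em Degrees of Unsolvability.} 1983, Springer.

\bibitem{11} L.A. Levin. Randomness Conservation Inequalities; Information and
Independence in Mathematical Theories. {\em Inform. Contr.,} 61(1):15-37, 1984.
Also arXiv:2607.23830.

\bibitem{12} A.E.M. Lewis. $\Pi^0_1$ Classes, Strong Minimal Covers and
Hyperimmune-Free Degrees. {\em Bull. London Math. Soc.,} 39:892-910, 2007.

\bibitem{13} L. Liu. Which DNR Can Be Minimal. arXiv preprint, 2019.

\bibitem{14} J.B. Paris. Measure and Minimal Degrees.
{\em Ann. Math. Logic,} 11:203-216, 1977.

\bibitem{15} P. Pudl\'ak. A New Proof of the Congruence Lattice Representation
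Theorem. {\em Algebra Universalis,} 6:269-275, 1976.

\bibitem{16} C. Spector. On Degrees of Recursive Unsolvability.
{\em Ann. of Math.,} 64:581-592, 1956.

\bibitem{17} M. Talagrand. Concentration of Measure and Isoperimetric
Inequalities in Product Spaces. {\em Publ. Math. IH\'ES,} 81:73-205, 1995.

\end{thebibliography}
\end{document}
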